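\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\RP{\mathbb{R}\mathrm{P}}
\def\CP{\mathbb{C}\mathrm{P}}
\def\BO{B\mathrm{O}}
\def\BU{B\mathrm{U}}
\def\MU{M\mathrm{U}}
\def\MR{M\mathbb{R}}
\def\BPa{BP\langle a\rangle}
\def\leq{\leqslant}
\def\geq{\geqslant}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\title{Gaps in cohomology and the number of cells
in a non-bounding manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A closed smooth manifold which is not a boundary has dimension
$2$, $4$, $8$ or~$16$ if it has three cells, and dimension $5$
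or~$10$ if it has four. We prove that the dimension is bounded
for every fixed number of cells: a non-bounding $d$-manifold
has non-zero mod~$2$ cohomology in at least
$\log_2d/(\log_2\log_2d+3)$ degrees. The proof factorises
Stiefel-Whitney classes through finite Postnikov systems. It
shows that a gap in the cohomology of any space forces an
exponentially longer gap in the Stiefel-Whitney classes of
its vector bundles.
\end{abstract}

\maketitle

\section*{Introduction}

How few cells can a closed smooth manifold have if it is not
a boundary? With three cells, its mod~$2$ cohomology is that
of $\RP^2$ or one of the iterated doubles of this algebra, and
its dimension is $2$, $4$, $8$ or~$16$ by the theorems of
Milnor~\cite{Milnor} and Adams~\cite{Adams}; such manifolds
were studied by Eells \& Kuiper~\cite{EK}. Floyd~\cite{Floyd}
took up the problem and settled the case of four cells (we
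count the $0$-cell). Here only the dimensions $5$ and~$10$
occur, corresponding to the cohomology of
$\mathrm{SU}(3)/\mathrm{SO}(3)$ and its double. As far as we
know, it has remained open whether a larger fixed number of
cells bounds the dimension.

We will show that it always does. By Theorem~\ref{thm:Cells},
a non-bounding manifold of dimension $d\geq2$ has non-zero
mod~$2$ cohomology in at least
\[
\frac{\log_2d}{\log_2\log_2d+3}
\]
degrees. In particular, for each odd~$r$, Morse functions with
exactly $r$ critical points exist in only finitely many
dimensions.

The problem is in the spirit of Baker's treatment of the iterated doubles
of the Joker~\cite{Baker}, continued by Baker \&
Bauer~\cite{BB}. Doubling preserves the number of cells and
widens the gaps between them. Eventually Adams' factorisation
of $\Sq^{2^k}$ makes a non-zero operation pass through groups
which are zero. Any complex of large dimension with few cells
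also has wide gaps, but Adams' factorisation is no longer
enough. It requires the lower squares to vanish, and it has a
term passing through the degree just below the top one, where
there may well be a cell.

We replace it by a factorisation of the Stiefel-Whitney
class~$w_{2^k}$ whose intermediate degrees lie in a window
that we are free to move (Theorem~\ref{thm:Factorisation}).
Placing the window inside a gap gives Theorem~\ref{thm:Gap},
which implies the following. If $j\geq2$ is a power of~$2$
and $X$ is any space, then for every real vector bundle~$\xi$
over~$X$,
\[
H^q(X;\F_2)=0\ \text{ for }\ j\leq q\leq(4s+2)j
\quad\Longrightarrow\quad
w_i(\xi)=0\ \text{ for }\ j\leq i<2^{s+1}j.
\]
Doubling enters the proof as well. We first work with
$H^*(\BU;\F_2)$, the double of $H^*(\BO;\F_2)$, where complex
cobordism is available, and then use complex conjugation to
halve the result. In the last section we use doubling to find
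a manifold of dimension~$32$ asked for by
Hoekzema~\cite{Hoekzema2}.

The closest earlier result that we know is Stong's calculation
for the connective covers of~$\BO$~\cite{Stong}. It gives an
exponential vanishing range when the gap begins in degree~$1$,
but does not apply when there are cells below the gap on which
the bundle is non-trivial. Atiyah \& Hirzebruch~\cite{AH}
proved a vanishing theorem over $9$-fold suspensions, and
Schwartz~\cite{Schwartz} and Kuhn~\cite{Kuhn1} ruled out
certain patterns of Steenrod operations crossing gaps in the
cohomology of a space. Our tools are Wilson's splitting
theorem~\cite{Wilson}, Real cobordism, and a form of Kuhn's
principle~\cite{Kuhn2} that each step of Adams filtration
doubles the range in which an infinite loop map is trivial in
homology. We need an equivariant version of the last of these,
which is proved in Appendix~\ref{app:Units}.

\tableofcontents

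\section*{Conventions \& notations}

Homology and cohomology have coefficients in~$\F_2$ unless
others are shown, and $H=H\F_2$. Logarithms are to base~$2$.
Spaces have the homotopy type of CW~complexes. Manifolds are
smooth and closed, and \emph{non-bounding} refers to unoriented
cobordism. For a spectrum~$E$ we put
$\underline{E}_k=\Omega^\infty\Sigma^kE$, and $\tau$ denotes
Postnikov truncation.

Let $G$ be the group of order~$2$. By a $G$-space or
$G$-spectrum we mean a functor from $BG$ to the
$\infty$-category of spaces or spectra; $G$-maps and their
homotopies are understood in the same sense. The Borel
cohomology $H^q_G(Y)=H^q(Y_{hG})$ is then the set of homotopy
classes of $G$-maps $Y\to K(\F_2,q)$, and $H^*(BG)=\F_2[t]$.
The group acts trivially on $H$ and~$\BO$, and by conjugation
on $\BU$, on $\CP^k$ and on the representation
$\rho=\mathbb{C}$.

Given integers $a\geq1$ and $s\geq0$, we always write
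\[
j=2^a,\qquad n=2^{a+s},\qquad
m=m(a,s)=2j+s\sum_{e=1}^a2(2^e-1).
\]
Thus $m=2j+s(4j-2a-4)\leq(4s+2)j$, and $m$ increases with~$s$.

\section{Doubling and halving}\label{sec:Halving}

The double $\Delta P$ of an algebra~$P$ over the Steenrod
algebra is the same algebra with degrees multiplied by~$2$.
On it, $\Sq^{2i}$ acts as $\Sq^i$ does on~$P$, and the odd
squares act trivially. We write $\Delta^{(k)}$ for the $k$-th
iterate. For example, $H^*(\BU)\cong\Delta H^*(\BO)$, with
$c_i$ corresponding to~$w_i$.

We will undo doubling by a device from the theory of
conjugation spaces~\cite{HHP}. Let $f\colon X\to Y$ be a
$G$-map, where $G$ acts trivially on~$X$, and let
$u\in H^{2n}_G(Y)$. The \emph{half} of~$u$ along~$f$ is the
coefficient of~$t^n$ in
\[
f^*u\in H^*_G(X)=H^*(X)[t].
\]
It lies in $H^n(X)$ and is natural in both $X$ and~$Y$. Let
\[
\lambda\colon(\CP^1)^n\to\BU
\]
be the $G$-map classifying the sum of the canonical line
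bundles of the factors.

\begin{lem}\label{lem:Half}
Suppose that the non-equivariant class underlying
$u\in H^{2n}_G(\BU)$ has non-zero pullback along~$\lambda$.
Then the half of~$u$ along the complexification map
$\BO\to\BU$ is congruent to~$w_n$ modulo decomposables.
\end{lem}
\begin{proof}
Let $x_k\in H^2_G((\CP^1)^n)$ be the Thom class of the $k$-th
factor $\CP^1=S^\rho$. Its restriction to $(\RP^1)^n$ is
$z_kt$, where $z_k$ generates $H^1$ of the $k$-th circle. The
products $x_S=\prod_{k\in S}x_k$ for $S\subseteq\{1,\ldots,n\}$
form a basis over~$\F_2[t]$, so
\[
\lambda^*u=\sum_S\varepsilon_S\,x_S\,t^{2n-2|S|},
\qquad\varepsilon_S\in\F_2,
\]
and $\varepsilon_{\{1,\ldots,n\}}=1$ by assumption. This
restricts to $\sum_S\varepsilon_Sz_St^{2n-|S|}$. Hence the
half of~$u$ pulls back to $z_1\cdots z_n$ on $(\RP^1)^n$.

On the other hand, $w_i$ pulls back to the $i$-th elementary
symmetric function of the~$z_k$. Since $z_k^2=0$, a monomial
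$w_{i_1}\cdots w_{i_l}$ of degree~$n$ pulls back to
$z_1\cdots z_n$ times $n!/(i_1!\cdots i_l!)$. As $n$ is a power
of~$2$, this coefficient is odd only for the monomial~$w_n$.
\end{proof}

\section{Some recollections on Real cobordism and Wilson spaces}
\label{sec:Recollections}

Conjugation makes $\MU$ into an $\mathcal{E}_\infty$ ring in
$G$-spectra, denoted~$\MR$. We need the following facts, for
which see Araki~\cite{Araki}, Hu \& Kriz~\cite{HK}, and Hill,
Hopkins \& Ravenel~\cite{HHR}. They also hold after localising
at~$2$.
\begin{itemize}
\item[(R1)]
For $i\geq1$, the $i$-th Conner-Floyd Chern class underlies a
$G$-map $\BU\to\Omega^\infty(S^{i\rho}\wedge\MR)$ whose
restriction to $\BU(i-1)$ is null as a $G$-map.
\item[(R2)]
Every $x\in\pi_{2i}(\MU)$ underlies a $G$-map
$\bar x\colon S^{i\rho}\to\MR$.
\item[(R3)]
If the mod~$2$ Hurewicz image of~$x$ is zero, then $\bar x$ can
be chosen so that its composite with $\MR\to H\wedge\MR$ is null.
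\end{itemize}
To see the last of these, choose $\bar x$ in the genuine
equivariant stable category. There
$H\underline{\F}_2\wedge\MR$ is a wedge of spectra
$S^{k\rho}\wedge H\underline{\F}_2$, and
$\pi^G_{l\rho}(H\underline{\F}_2)=0$ for $l\neq0$. So
$\pi^G_{i\rho}(H\underline{\F}_2\wedge\MR)$ restricts
isomorphically to $H_{2i}(\MU)$.

Regard $BP$ as a retract of $\MU_{(2)}$ in the usual way. Choose
polynomial generators $g_i\in\pi_{2i}(\MU_{(2)})$ so that
$g_{2^e-1}=v_e$ and the others map to zero in $\pi_*(BP)$, and
put $v_0=2$. All the~$v_e$ have trivial mod~$2$ Hurewicz image,
and we choose the~$\bar v_e$ as in~(R3). Taking iterated
cofibres in $\MR_{(2)}$-modules, define
\[
E=S^{j\rho}\wedge\MR_{(2)}/(\bar g_i:i\neq1,3,7,\ldots,2^a-1),
\qquad W=\Omega^\infty E.
\]
The underlying spectrum of~$E$ is $\Sigma^{2j}\BPa$, where
$\pi_*(\BPa)=\Z_{(2)}[v_1,\ldots,v_a]$. The $j$-th Chern class
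gives a $G$-map
\[
c\colon\BU\to W
\]
which is null on $\BU(j-1)$.

The homology of~$W$ is controlled by two classical results. The
first applies because $2j<2(2^{a+1}-1)$ when $a\geq1$.

\begin{thm}[Wilson~{\cite[section~5]{Wilson}}]\label{thm:Wilson}
If $k$ is even and $0<k<2(2^{a+1}-1)$, then the natural map
$\underline{BP}_k\to\underline{\BPa}_k$ has a homotopy section,
and the Pontryagin ring $H_*(\underline{\BPa}_k)$ is polynomial.
\end{thm}

\begin{thm}[Ravenel \& Wilson~{\cite[section~4]{RW}}]\label{thm:RW}
The Hopf ring $H_*(\underline{\MU}_{2*})$ is generated by the
classes~$[x]$ for $x\in\pi_*(\MU)$, together with the image of
$H_*(\CP^\infty)$ under the complex orientation
$\CP^\infty\to\underline{\MU}_2$.
\end{thm}

Here are the two consequences that we will use. The idea of
lifting the Hopf ring generators equivariantly appears in
Kitchloo \& Wilson~\cite{KW}; for stronger results on these
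spaces see Hill \& Hopkins~\cite{HH}.

\begin{lem}\label{lem:Extend}
The restriction $H^*_G(W)\to H^*(W)$ is surjective.
\end{lem}
\begin{proof}
The two products in the Hopf ring are induced by addition and
multiplication in $\MU$-cohomology. So by Theorem~\ref{thm:RW},
$H_*(\underline{\MU}_{2j})$ is spanned by the images of maps
$(\CP^\infty)^k\to\underline{\MU}_{2j}$ which represent
polynomials over $\pi_*(\MU)$ in the first Chern classes of the
factors. By (R1) and~(R2), each such map underlies a $G$-map to
$\Omega^\infty(S^{j\rho}\wedge\MR)$. By Theorem~\ref{thm:Wilson},
$H_*(\underline{\MU}_{2j})\to H_*(W)$ is surjective. We therefore
have a family of $G$-maps $(\CP^\infty)^k\to W$ which is jointly
injective on~$H^*(W)$.

It follows that $G$ acts trivially on~$H^*(W)$, and that this
family is jointly injective on the $\mathrm{E}_2$-term of the
Serre spectral sequence for $W_{hG}\to BG$. The corresponding
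spectral sequences for the $(\CP^\infty)^k$ collapse, since the
generator of $H^*(\CP^\infty)$ extends to the equivariant
class~$w_2$ of the canonical bundle. Hence the spectral sequence
for~$W$ collapses too.
\end{proof}

The next calculation is modelled on the familiar one for
James-Hopf invariants.

\begin{lem}\label{lem:Detect}
The map $c\lambda\colon(\CP^1)^n\to W$ sends the fundamental
class to a non-zero element of~$H_{2n}(W)$.
\end{lem}
\begin{proof}
Let $\iota\colon S^{2j}\to W$ be given by the unit, and let
$y\in H_{2j}(W)$ be its Hurewicz image, which is non-zero. For
each $j$-element subset $S\subseteq\{1,\ldots,n\}$, let
$p_S\colon(\CP^1)^n\to S^{2j}$ be the projection onto the smash
product of the factors in~$S$. By the Whitney formula,
$c\lambda$ is the sum of the maps $\iota p_S$ in the
$H$-space~$W$. So it factors as
\[
(\CP^1)^n\xrightarrow{\;(p_S)\;}\prod_SS^{2j}
\longrightarrow\prod_SW\longrightarrow W.
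\]

A basis of $H_{2n}(\prod_SS^{2j})$ is indexed by the collections
of~$2^s$ distinct subsets~$S$, and each basis element maps
to~$y^{2^s}$. Computing cup products in $(\CP^1)^n$ shows that a
collection occurs in the image of the fundamental class exactly
when it partitions $\{1,\ldots,n\}$. The number of these
partitions is
\[
\frac{n!}{(j!)^{2^s}\,(2^s)!},
\]
whose $2$-adic valuation is $(n-1)-2^s(j-1)-(2^s-1)=0$. Thus the
fundamental class maps to~$y^{2^s}$, which is non-zero by
Theorem~\ref{thm:Wilson}.
\end{proof}

\section{Factorising Stiefel-Whitney classes}
\label{sec:Factorising}

The space~$W$ has homotopy in arbitrarily high degrees, and the
next step is to discard most of it. Form the iterated cofibre
\[
Q=E/(\bar v_0^{\,s+1},\bar v_1^{\,s+1},\ldots,\bar v_a^{\,s+1}).
\]
Its underlying homotopy groups are those of
\[
\Z[v_1,\ldots,v_a]/(2^{s+1},v_1^{s+1},\ldots,v_a^{s+1})
\]
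shifted up by~$2j$. They are finite $2$-groups, and the highest
non-zero one is in degree~$m$.

\begin{lem}\label{lem:Truncate}
The homomorphism $H^{2n}_G(\Omega^\infty Q)\to H^{2n}_G(W)$ is
surjective.
\end{lem}
\begin{proof}
We use the terminology of Appendix~\ref{app:Units}. The spectrum
$E$ is $(2j-1)$-connected, and $2n<2^{s+1}\cdot2j$. By
Lemma~\ref{lem:Units} there is a $G$-map $E\to T$, where $T$ has
length at most $s+1$, such that
$H^{2n}_G(\Omega^\infty T)\to H^{2n}_G(W)$ is surjective. It is
enough to extend this map over~$Q$.

Let $Z$ be any $\MR_{(2)}$-module. Multiplication by~$\bar v_e$
followed by $Z\to H\wedge Z$ factors as
\[
S^{(2^e-1)\rho}\wedge Z\longrightarrow
H\wedge\MR_{(2)}\wedge Z\longrightarrow H\wedge Z,
\]
and the first of these maps is null by~(R3). Thus multiplication
by~$\bar v_e^{\,s+1}$ is a composite of $s+1$ maps which are
$H$-null. By Lemma~\ref{lem:Null}, every $G$-map $Z\to T$ extends
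over $Z/\bar v_e^{\,s+1}$. This is again an $\MR_{(2)}$-module,
so we may start with $Z=E$ and take $e=0,1,\ldots,a$ in turn.
\end{proof}

\begin{thm}\label{thm:Factorisation}
For $a\geq1$ and $s\geq0$ there are a connected infinite loop
space~$K$, a map $\kappa\colon\BO\to K$ and a class
$\theta\in H^n(K)$ with the following properties.
\begin{itemize}
\item[(a)]
Each $\pi_q(K)$ is a finite $2$-group, and is trivial unless
$j\leq q\leq m$.
\item[(b)]
In $H^*(\BO)$ we have
$\kappa^*\theta\equiv w_n\pmod{(w_i:j\leq i<n)}$.
\end{itemize}
\end{thm}
\begin{proof}
Take $K=\Omega^\infty\tau_{\geq j}(Q^{hG})$. The spectral sequence
\[
H^p(G;\pi_{q+p}(Q))\Longrightarrow\pi_q(Q^{hG})
\]
gives~(a). There is a canonical $G$-map $K\to\Omega^\infty Q$,
where $G$ acts trivially on~$K$.

Since $G$ acts trivially on~$\BO$, the composite $G$-map
\begin{equation}\label{eq:Composite}
\BO\longrightarrow\BU\xrightarrow{\;c\;}W
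\longrightarrow\Omega^\infty Q
\end{equation}
corresponds to a map $\BO\to\Omega^\infty(Q^{hG})$. This is null
on $\BO(j-1)$, so it extends over the cofibre $\BO/\BO(j-1)$. The
cofibre is $(j-1)$-connected, so the extension lifts to~$K$. We
obtain a map $\kappa\colon\BO\to K$ which is null on $\BO(j-1)$
and whose composite with $K\to\Omega^\infty Q$
is~\eqref{eq:Composite}.

By Lemma~\ref{lem:Detect}, some class in $H^{2n}(W)$ has non-zero
pullback along~$c\lambda$. By Lemmas~\ref{lem:Extend}
and~\ref{lem:Truncate}, it is the image of a class
$u\in H^{2n}_G(\Omega^\infty Q)$. Let $\theta$ be the half of~$u$
along $K\to\Omega^\infty Q$. Then $\kappa^*\theta$ is the half
of~$u$ along~\eqref{eq:Composite}, so by Lemma~\ref{lem:Half} it
is the sum of~$w_n$ and some monomials in $w_1,\ldots,w_{n-1}$.
It also restricts to zero in
$H^*(\BO(j-1))=\F_2[w_1,\ldots,w_{j-1}]$. Hence each of these
monomials involves some~$w_i$ with $i\geq j$, which proves~(b).
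\end{proof}

\section{Some non-realisability results}\label{sec:Nonrealisability}

We can now apply the factorisation to a space with a gap in its
cohomology. No assumption is made about the cohomology below or
above the gap.

\begin{thm}\label{thm:Gap}
Let $a\geq1$ and $s\geq0$, and let $X$ be a space for which
\[
H^q(X)=0\quad\text{whenever}\quad
2^a\leq q\leq2^{a+1}+s(2^{a+2}-2a-4).
\]
Then every real vector bundle~$\xi$ over~$X$ satisfies
\[
w_i(\xi)=0\quad\text{whenever}\quad2^a\leq i<2^{a+s+1}.
\]
\end{thm}
\begin{proof}
We use induction on~$i$, so assume that $w_l(\xi)=0$ for
$2^a\leq l<i$.

Suppose that $i=2^{a+s'}$ with $0\leq s'\leq s$, and apply
Theorem~\ref{thm:Factorisation} to the pair $(a,s')$. Since
$m(a,s')\leq m(a,s)$ and the homotopy groups of~$K$ are finite
$2$-groups, $H^q(X;\pi_q(K))=0$ for every~$q$. By obstruction
theory, the composite of~$\kappa$ with the classifying map
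of~$\xi$ is null. So $\theta$ pulls back to zero on~$X$. By
part~(b) and the inductive hypothesis, this pullback
is~$w_i(\xi)$.

Otherwise $i=2^b+k$ with $b\geq a$ and $0<k<2^b$. The Wu formula
gives
\[
\Sq^kw_{2^b}\equiv\binom{2^b-1}{k}w_i
\pmod{(w_l:2^b\leq l<i)}.
\]
The binomial coefficient is odd, so again $w_i(\xi)=0$.
\end{proof}

\begin{rem}\label{rem:Stong}
For $k\geq1$, let $X$ be the $8k$-connected cover of~$\BO$. Taking
$a=1$ and $s=4k-2$ shows that the universal bundle over~$X$ has
$w_i=0$ for $0<i<2^{4k}$. By Stong's theorem~\cite{Stong} it has
$w_{2^{4k}}\neq0$, so in these cases the conclusion of
Theorem~\ref{thm:Gap} is sharp.
\end{rem}

\begin{cor}\label{cor:Count}
Suppose that a real vector bundle over~$X$ has $w_i\neq0$ for
some $i\geq2$, and put $\ell=\lfloor\log i\rfloor$. Then
$H^q(X)\neq0$ for at least $\ell/(\log\ell+3)$ positive values
of~$q$.
\end{cor}
\begin{proof}
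Let $1\leq a\leq\ell$ and $s=\ell-a$, so that
$2^a\leq i<2^{a+s+1}$. By Theorem~\ref{thm:Gap} there is a
degree~$q$ with $H^q(X)\neq0$ and
\[
2^a\leq q\leq(4s+2)2^a<4\ell\cdot2^a.
\]
For fixed~$q$, these inequalities confine~$a$ to an interval of
length $\log\ell+2$. So each~$q$ accounts for at most
$\log\ell+3$ of the $\ell$ values of~$a$.
\end{proof}

\begin{thm}\label{thm:Cells}
Let $M$ be a non-bounding manifold of dimension $d\geq2$. Then
$H^q(M)\neq0$ for at least
\[
\frac{\log d}{\log\log d+3}
\]
values of~$q$. Hence every CW~complex homotopy equivalent to~$M$
has cells in at least this many dimensions.
\end{thm}
\begin{proof}
Put $L=\log d$, and let $r$ be the number of positive degrees in
which $H^*(M)$ is non-zero. We must show that
$r+1\geq L/(\log L+3)$, so we may assume that $r<L$.

By Thom's theorem, some product $w_{i_1}\cdots w_{i_k}$ of
tangential Stiefel-Whitney classes of positive degrees is
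non-zero in $H^d(M)$. Its initial partial products are non-zero
and lie in distinct degrees, so $k\leq r$. Therefore one of its
factors has degree $i\geq d/r>d/L>1$. The integer
$\ell=\lfloor\log i\rfloor$ satisfies $L-\log L-1<\ell\leq L$, and
Corollary~\ref{cor:Count} gives
\[
r\geq\frac{\ell}{\log\ell+3}
>\frac{L-\log L-1}{\log L+3}
>\frac{L}{\log L+3}-1.
\qedhere
\]
\end{proof}

\begin{cor}\label{cor:Finite}
Let $r\geq1$.
\begin{itemize}
\item[(a)]
Only finitely many unoriented cobordism classes contain a
manifold homotopy equivalent to a CW~complex with at most $r$
cells.
\item[(b)]
If $r$ is odd, then manifolds with total mod~$2$ Betti
number~$r$ occur in only finitely many dimensions. The same is
true of manifolds admitting a Morse function with exactly $r$
critical points.
\end{itemize}
\end{cor}
\begin{proof}
Part~(a) follows from Theorem~\ref{thm:Cells} because each
cobordism group is finite. The manifolds in~(b) have cohomology
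in at most $r$ degrees. Their Euler characteristics are odd, so
they do not bound.
\end{proof}

We also find that high iterated doubles cannot be made
realisable by tensoring with a fixed algebra.

\begin{cor}\label{cor:Doubles}
Let $M$ and $M'$ be connected manifolds, where $w_i(M)\neq0$ for
some $i>0$. For all large~$k$, no manifold has cohomology
isomorphic to $\Delta^{(k)}H^*(M)\otimes H^*(M')$ as an algebra
over the Steenrod algebra.
\end{cor}
\begin{proof}
By Wu's theorem, the total Stiefel-Whitney class of such a
manifold would be the product of the $k$-fold double of~$w(M)$
with~$w(M')$. Hence it would have $w_{2^ki}\neq0$. The number of
degrees in which it has cohomology is bounded independently
of~$k$, which contradicts Corollary~\ref{cor:Count} when $k$ is
large.
\end{proof}

\section{Some realisations by Grassmannians}\label{sec:Grassmannians}

A manifold with cohomology $\Delta^{(4)}H^*(\RP^2)$ would have
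dimension~$32$, odd Euler characteristic, and $w_i=0$ for
$0<i<16$. Although this algebra is not realisable, we can ask
for just those three properties. Hoekzema~\cite{Hoekzema1} showed
that the last two force the dimension to be a multiple of~$32$,
and asked in~\cite{Hoekzema2} whether dimension~$32$ itself, and
more generally every multiple of it, can occur. We obtain
examples by doubling twice the real Grassmannians
$\Gr_2(\mathbb{R}^{4k+2})$, which are spin manifolds with odd
Euler characteristic.

\begin{thm}\label{thm:Grassmannian}
For $k\geq1$, the quaternionic Grassmannian $\Gr_2(\HH^{4k+2})$
has dimension~$32k$, odd Euler characteristic, and $w_i=0$ for
$0<i<16$.
\end{thm}
\begin{proof}
The dimension is $4\cdot2\cdot4k$. There are
$\binom{4k+2}{2}=(2k+1)(4k+1)$ Schubert cells, so the Euler
characteristic is odd. If $\gamma$ is the canonical bundle, then
as real bundles
\[
T\Gr_2(\HH^{4k+2})\oplus\Hom_{\HH}(\gamma,\gamma)\cong(4k+2)\gamma.
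\]
By the splitting principle we may write $\gamma=L_1\oplus L_2$,
where $L_p$ is a quaternionic line bundle with $w(L_p)=1+h_p$ and
$h_p$ has degree~$4$. The bundle $\Hom_{\HH}(L_p,L_q)$ has real
rank~$4$ and total class $1+h_p+h_q$, as we see by restricting the
universal example over $\HH\mathrm{P}^\infty\times\HH\mathrm{P}^\infty$
to each factor. With $e_1=h_1+h_2$ and $e_2=h_1h_2$, the total
class of the tangent bundle is therefore
\[
\frac{(1+e_1+e_2)^{4k+2}}{(1+e_1)^2}
=(1+e_1^4+e_2^4)^k\Bigl(1+\frac{e_2^2}{1+e_1^2}\Bigr).
\]
Every term of positive degree here has degree at least~$16$.
\end{proof}

\section*{Concluding remarks}

We have not determined the true rate of growth in
Theorem~\ref{thm:Cells}. The projective spaces
$\HH\mathrm{P}^{2k}$ are non-bounding with $d/4+1$ cells, and we
know of no family in which the number of cells grows more slowly
than linearly in~$d$.

Our proof needs a vector bundle in order to obtain Chern classes
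in Real cobordism, so it does not apply to Poincar\'e complexes.
The corresponding question for spherical fibrations seems to be
much harder. Over the Moore space $S^{2^k-1}\cup_2e^{2^k}$, the
existence of such a fibration with $w_{2^k}\neq0$ is already the
strong form of the Kervaire invariant problem,
see~\cite{BJM,HHR}.

\appendix
\section{Some results on spectra of units}\label{app:Units}

A map of $G$-spectra $Y\to Z$ is \emph{$H$-null} if its composite
with $Z\to H\wedge Z$ is null. A $G$-spectrum has \emph{length at
most~$1$} if it is an $H$-module in $G$-spectra. For $N\geq2$, we
say that $T$ has \emph{length at most~$N$} if there is a fibre
sequence $T'\to T\to T''$ in which $T'$ has length at most $N-1$
and $T''$ is an $H$-module. The first lemma is the standard one
from the theory of Adams resolutions.

\begin{lem}\label{lem:Null}
Let $Z_N\to\cdots\to Z_1\to Z_0$ be a sequence of $H$-null maps,
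and let $T$ have length at most~$N$. Then every $G$-map
$Z_0\to T$ becomes null on~$Z_N$.
\end{lem}
\begin{proof}
A map from $Z_0$ to an $H$-module factors through $H\wedge Z_0$,
so it becomes null on~$Z_1$. This proves the case $N=1$. In
general it shows that $Z_1\to T$ lifts to~$T'$, and we use
induction.
\end{proof}

The next result is a version of Kuhn's theorem~\cite{Kuhn2} on
Adams filtration and the homology of infinite loop spaces. We
derive it from the truncated logarithm of Mathew \&
Stojanoska~\cite[section~5]{MS}. Every construction in the proof
is functorial, and so is compatible with the action of~$G$.

\begin{lem}\label{lem:Units}
Let $b\geq2$ and $N\geq1$, and let $E$ be a $G$-spectrum whose
underlying spectrum is $(b-1)$-connected. There is a $G$-map
$E\to T$, where $T$ has length at most~$N$, such that
\[
H^q_G(\Omega^\infty T)\longrightarrow H^q_G(\Omega^\infty E)
\]
is surjective for $q<2^Nb$.
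\end{lem}
\begin{proof}
Consider
\[
A=\tau_{<2^Nb}\bigl(H\wedge\Sigma^\infty_+\Omega^\infty E\bigr).
\]
This is an $\mathcal{E}_\infty$ $H$-algebra with $G$-action. It
has $\pi_0(A)=\F_2$ and $\pi_q(A)=0$ for $0<q<b$. Let
$T=\mathrm{gl}_1A$ be its spectrum of units, so that
$\Omega^\infty T$ is the component of~$1$ in $\Omega^\infty A$.
The functor $\mathrm{gl}_1$ is right adjoint to
$\Sigma^\infty_+\Omega^\infty$ on connective spectra,
see~\cite{ABGHR}. So the ring map
$\Sigma^\infty_+\Omega^\infty E\to A$ corresponds to a $G$-map
$E\to T$, and the composite
\[
\Omega^\infty E\longrightarrow\Omega^\infty T
\subseteq\Omega^\infty A
\]
is the map of spaces adjoint to that ring map.

A class in $H^q_G(\Omega^\infty E)$ is a $G$-map
$\Sigma^\infty_+\Omega^\infty E\to\Sigma^qH$. It extends
$H$-linearly over $H\wedge\Sigma^\infty_+\Omega^\infty E$, and if
$q<2^Nb$ the extension factors through~$A$. Applying
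$\Omega^\infty$ and restricting to $\Omega^\infty T$ gives a
preimage in $H^q_G(\Omega^\infty T)$.

It remains to bound the length of~$T$. Translation by~$1$ is an
equivalence of pointed $G$-spaces
$\Omega^\infty\tau_{\geq1}A\simeq\Omega^\infty T$. For $k\geq2$,
the functor $\Omega^\infty$ from spectra with homotopy in degrees
$[k,2k-1]$ to pointed spaces is fully faithful. Indeed, if $Z$ is
$(k-1)$-connected then the fibre of
$\Sigma^\infty\Omega^\infty Z\to Z$ is $(2k-1)$-connected. The
induced functor on objects with $G$-action is then fully faithful
as well, so there are equivalences of $G$-spectra
\[
\tau_{[k,2k-1]}T\simeq\tau_{[k,2k-1]}A.
\]
The right hand side is an $H$-module. The homotopy of~$T$ lies in
degrees $[b,2^Nb-1]$, so taking $k=b,2b,\ldots,2^{N-1}b$ shows
that $T$ has length at most~$N$.
\end{proof}

\end{document}
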